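\documentclass[12pt]{article}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{{\sc Theorem}}
\newtheorem{lem}{{\sc Lemma}}
\newtheorem{cor}{{\sc Corollary}}
\newtheorem{defn}{{\sc Definition}}

\newcommand{\qed}{\hspace*{\fill} Q.E.D.}
\newcommand{\qqed}{\hspace*{\fill} $\Box$}
\newcommand{\step}[2]{\vspace{5mm}\noindent{\sc Step #1. \quad}#2\par\vspace{3mm}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Sy}{{\mathfrak S}}
\newcommand{\RR}{{\mathcal R}}

\title{On irreducible symplectic manifolds\\ covered by proper subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when a compact irreducible symplectic manifold is simple,
that is, when its very general point lies on no proper subvariety of
positive dimension. Algebraic dimension zero is a necessary condition.
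We prove that in dimension at least six it is also sufficient, with
exactly two exceptions up to bimeromorphism: Douady spaces of points on
$K3$ surfaces and generalized Kummer manifolds. In dimension four the
exceptions are finite quotients of products of two surfaces. No
assumption is made on the deformation type or on the Picard group.
\end{abstract}

\section{Introduction}

We start with two definitions.

\begin{defn}
An irreducible symplectic manifold is a simply connected compact
K\"ahler manifold $X$ with $H^0(X,\Omega^2_X)=\C\sigma$, where $\sigma$
is nondegenerate at every point.
\end{defn}

\begin{defn}
Let $M$ and $M'$ be compact manifolds bimeromorphic to K\"ahler
manifolds.
\begin{enumerate}
\item $M$ is simple if a very general point of $M$ lies on no
      irreducible compact subvariety $V$ with $0<\dim V<\dim M$.
\item A cover $M'\dashrightarrow M$ is a generically finite dominant
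      meromorphic map. Two manifolds are commensurable if they have a
      common cover.
\end{enumerate}
\end{defn}

Simple manifolds are the basic pieces in the bimeromorphic
classification of non-algebraic K\"ahler manifolds
\cite{fujiki-ss,campana}. Simplicity and the algebraic dimension $a(M)$
depend only on the commensurability class, and a simple manifold of
dimension at least two has $a(M)=0$. A very general deformation of an
irreducible symplectic manifold is simple \cite{fujiki-v,verbitsky-t}.
For an arbitrary one of algebraic dimension zero, the following is
known.

\begin{thm}[Fujiki \cite{fujiki-ss}, Campana--Oguiso--Peternell \cite{cop}]
\label{iso}
An irreducible symplectic manifold $X$ with $a(X)=0$ is commensurable
with $Z^k$ for some simple compact K\"ahler manifold $Z$ and some
$k\ge1$.
\end{thm}

Thus $X$ is simple exactly when $k=1$. The theorem leaves open which $Z$
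and $k$ occur, and which $X$ have $k>1$. There are two evident examples
with $k>1$: the Douady space $S^{[n]}$ of a $K3$ surface $S$, and the
generalized Kummer manifold $K_n(A)$ of a two-dimensional torus $A$
\cite{beauville}. We prove that from dimension six on there are no
others.

\begin{thm}\label{main}
Let $X$ be an irreducible symplectic manifold of dimension $2n\ge4$ with
$a(X)=0$.
\begin{enumerate}
\item $X$ fails to be simple if and only if it is bimeromorphic to
      $Y/G$, where $Y$ is a product of $n$ $K3$ surfaces or a torus
      isogenous to the $n$-th power of a two-dimensional torus, and $G$
      is a finite group preserving a symplectic form on $Y$.
\item If $n\ge3$, then $X$ fails to be simple if and only if it is
      bimeromorphic to some $S^{[n]}$ or to some $K_n(A)$.
\item If $X$ is simple, it is not commensurable with a torus.
\end{enumerate}
\end{thm}

Bimeromorphic irreducible symplectic manifolds are deformation
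equivalent \cite{huybrechts-k}. So for O'Grady's two deformation types,
and for any type of dimension at least six other than those of $S^{[n]}$
and $K_n(A)$, simplicity is equivalent to $a(X)=0$.

The strong SYZ theorem, proved in the recent preprint \cite{openai} (see
also \cite{em}), states that a nef line bundle with nonzero isotropic
first Chern class on an irreducible symplectic manifold is semiample.
With it we can treat all algebraic dimensions. It is used only in the
following corollary.

\begin{cor}\label{all}
An irreducible symplectic manifold of dimension $2n\ge6$ fails to be
simple if and only if it is projective, or has a Lagrangian fibration,
or is bimeromorphic to some $S^{[n]}$ or $K_n(A)$.
\end{cor}

\noindent
{\sc Example. \quad}
Let $X$ be a deformation of $S^{[n]}$, $n\ge3$, whose Picard group is
generated by a class $\delta$ of Beauville--Bogomolov square
$q(\delta)<0$. Then $a(X)=0$. If $q(\delta)\ne2-2n$, then $X$ is not
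bimeromorphic to a Douady space, and so it is simple. This applies to
$q(\delta)=-2$, although $X$ then contains a uniruled divisor, just as
$S^{[n]}$ does.

\vspace{5mm}
\noindent
{\sc Remark. \quad}
The difficulty in Theorem \ref{main} comes from the divisors of $X$: if
there are none, every cover of $X$ is bimeromorphic to $X$
(cf.\ \cite{cop}). The estimate in Step 2 is the age argument of Reid
and Tai, in the spirit of \cite{kl}. Symplectic quotients of products of
surfaces were studied by Fujiki \cite{fujiki-v} in dimension four, and
quotients of tori by Andreatta and Wi\'sniewski \cite{aw}. We do not
list the groups $G$ for $n=2$; Steps 4 and 5 both need $n\ge3$.

\section{Proof of Theorems}

Besides Theorem \ref{iso}, we rely on two known results. A
{\it reflection} of a symplectic vector space is a symplectic
automorphism $g$ of finite order with ${\rm rank}(g-1)=2$. A
{\it reflection} of a symplectic manifold is a symplectic automorphism
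of finite order whose fixed locus has a component of codimension two.

\begin{thm}\label{local}
Let $H\subset Sp(U)$ be a finite group, $\dim U=2k$, such that $U/H$ has
a projective symplectic resolution.
\begin{enumerate}
\item {\rm (Verbitsky \cite{verbitsky-o})} $H$ is generated by
      reflections.
\item {\rm (Bellamy, Schedler, Schmitt, Thiel
      \cite{bellamy,bs,bst1,bst2})}
      Suppose that $k\ge3$ and that $U$ is not an orthogonal sum of two
      nonzero $H$-stable symplectic subspaces. Then $H$ is either
      $\Sy_{k+1}$ acting on $\{v\in(\C^2)^{k+1}:\sum v_i=0\}$, or
      $\Gamma^k\rtimes\Sy_k$ acting on $(\C^2)^k$, with
      $1\ne\Gamma\subset SL_2(\C)$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{boucksom,huybrechts-k,av1,av2}]\label{cone}
Let $X$ be a non-projective irreducible symplectic manifold. A big and
modified nef class $\alpha\in H^{1,1}(X,\R)$ becomes nef on some
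irreducible symplectic manifold bimeromorphic to $X$.
\end{thm}

We recall how this follows from the cited papers. The modified nef cone
is $q$-dual to the pseudoeffective cone, and it is the closure of the
union of the K\"ahler cones of the bimeromorphic models
\cite{boucksom,huybrechts-k}. In particular $q(\alpha)>0$. These
K\"ahler cones are chambers cut out of the positive cone by the
hyperplanes orthogonal to the MBM classes \cite{av1}. The hyperplanes
are locally finite. For $b_2\ge5$ this is because primitive MBM classes
have bounded square \cite{av2}, and for $b_2\le4$ it is because the
Picard number is at most one. Hence $\alpha$ lies in the closure of a
single K\"ahler cone.

\vspace{3mm}
The proof of Theorem \ref{main} is divided as follows.
\begin{enumerate}
\item $X$ is bimeromorphic to a finite quotient of a torus or of a
      product of simple manifolds;
\item the simple factors are surfaces;
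\item the singularities of the quotient have symplectic resolutions;
\item for $n\ge3$, a product of $K3$ surfaces gives $S^{[n]}$;
\item for $n\ge3$, a torus gives $S^{[n]}$ or $K_n(A)$.
\end{enumerate}

\step{1}{$X$ is bimeromorphic to a finite quotient of a torus or of a
product of simple manifolds.}

A compact manifold $M$ with $a(M)=0$ contains only finitely many prime
divisors \cite{krasnov}. Let $M^\circ$ be the complement of their union,
and put $\pi(M)=\pi_1(M^\circ)$. Every nonempty Zariski open subset of
$M$ contained in $M^\circ$ has complement of codimension at least two in
$M^\circ$, and so has the same fundamental group.

A dominant meromorphic map $M\dashrightarrow N$ sends $M^\circ$, minus
the indeterminacy locus, into $N^\circ$. It therefore induces a
homomorphism $\pi(M)\to\pi(N)$. A cover is finite \'etale over a Zariski
open set, so it induces an injection with image of finite index.
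Conversely, by the Grauert--Remmert theorem, each subgroup of finite
index in $\pi(N)$ comes from a cover, unique up to bimeromorphism.

\begin{lem}\label{product}
Let $Z_1,\dots,Z_k$ be compact K\"ahler manifolds with
$a(Z_i)=h^{1,0}(Z_i)=0$. Then $\pi(\prod Z_i)=\prod\pi(Z_i)$, and every
cover of $\prod Z_i$ is dominated by a product of covers of the $Z_i$.
\end{lem}
{\sc Proof of lemma. \quad}
Since $h^{1,0}(Z_i)=0$, a line bundle on the product is an exterior
tensor product of line bundles $L_i$. Since $a(Z_i)=0$, we have
$h^0(L_i)\le1$. By the K\"unneth formula, every effective divisor is a
sum of pullbacks from the factors. Thus
$(\prod Z_i)^\circ=\prod Z_i^\circ$. A subgroup of finite index in
$\prod\pi(Z_i)$ contains the product of its intersections with the
factors, which gives the second assertion.
\qqed

\vspace{3mm}
Take $Z$ and $k$ as in Theorem \ref{iso}, and put $m=\dim Z$. We have
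$a(Z)=0$, and so $m\ge2$. There are two cases.

\vspace{3mm}
\noindent
{\it Case I. Some manifold commensurable with $Z$ has $h^{1,0}>0$.}
Its Albanese map is surjective because its algebraic dimension is zero
\cite{ueno}, and generically finite because it is simple. So we may take
$Z$ to be a simple torus. The torus $Z^k$ has algebraic dimension zero,
hence no divisors, and so all its covers are bimeromorphic to tori. In
particular $X$ has a Galois cover $Y$ which is a torus isogenous to
$Z^k$. Bimeromorphic self-maps of a torus are affine. Hence the Galois
group $G$ acts holomorphically, and $X$ is bimeromorphic to $Y/G$.

\vspace{3mm}
\noindent
{\it Case II. Every manifold commensurable with $Z$ has $h^{1,0}=0$.}
By Lemma \ref{product}, there is a cover
$P=Z_1\times\dots\times Z_k\dashrightarrow X$, where each $Z_i$ is a
cover of $Z$. The pullback of $\sigma$ to $P$ is a sum $\sum\sigma_i$ of
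two-forms on the factors, and each $\sigma_i$ has generic rank $m$.

Choose a subgroup $N\subset\pi(P)$ of finite index which is normal in
$\pi(X)$, and let $W$ be the corresponding Galois cover of $X$. Let
$f_i:W\dashrightarrow W_i$ be the part with connected fibres in the
Stein factorization of $W\dashrightarrow Z_i$.

\begin{lem}\label{permute}
The Galois group of $W$ over $X$ permutes the fibrations
$f_1,\dots,f_k$.
\end{lem}
{\sc Proof of lemma. \quad}
Let $g$ be a deck transformation, and let $\varphi:W\dashrightarrow Z_j$
be $g$ followed by the $j$-th projection. By Lemma \ref{product}, $W$ is
dominated by $P'=\prod Z'_i$, with $Z'_i$ a cover of $Z_i$. Let
$\varphi':P'\dashrightarrow Z_j$ be the induced map.

We can write $\varphi'^*\sigma_j=\sum\tau_i$, where $\tau_i$ is a
two-form on $Z'_i$. The generic ranks of the $\tau_i$ add up to $m$. Now
$\tau_i$ is the pullback of $\sigma_j$ by the restriction of $\varphi'$
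to a general slice $Z'_i\times\{{\rm point}\}$. As $Z'_i$ is simple,
this restriction is either constant or generically finite, and $\tau_i$
has rank $0$ or $m$ accordingly. So $\varphi'$ depends on exactly one
factor, say the $i$-th. Then $\varphi$ is $f_i$ followed by a cover
$W_i\dashrightarrow Z_j$. This means that $f_j\circ g$ and $f_i$ differ
by a bimeromorphic map of their bases.
\qqed

\vspace{3mm}
Let $K_j$ be the kernel of $N\to\pi(W_j)$. It is also the kernel of
$N\to\pi(Z_j)$. By Lemma \ref{permute}, conjugation by $\pi(X)$ permutes
the $K_j$, and so it permutes the groups
$$
 N_i=\bigcap_{j\ne i}K_j=N\cap\pi(Z_i).
$$
Therefore $N_1\times\dots\times N_k$ is a normal subgroup of finite
index in $\pi(X)$. The corresponding Galois cover of $X$ is a product
$Y=Y_1\times\dots\times Y_k$ of covers of the $Z_i$, and its Galois
group $G$ permutes the projections. In other words, $G$ acts
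bimeromorphically on the disjoint union of the $Y_i$. Since $G$ is
finite, we can make this action holomorphic by taking closures of graphs
and resolving equivariantly.

In both cases a $G$-invariant holomorphic two-form on $Y$ descends to
$X$ by the trace map, so it is a multiple of the pullback of $\sigma$.
In Case II it follows that $G$ permutes the factors transitively.

\step{2}{The simple factors are surfaces.}

Let $g$ be an automorphism of order $e$ with a fixed point $y$. Write
its eigenvalues on the cotangent space at $y$ as
$\exp(2\pi i a_j/e)$ with $0\le a_j<e$. The {\it age} of $g$ at $y$ is
$\sum a_j/e$.

\begin{lem}\label{age}
Let a finite group $G$ act faithfully on a compact manifold $Y$, and
suppose that $Y/G$ is bimeromorphic to $X$. Then $G$ is generated by
elements which have age at most one at some fixed point. If the pullback
of $\sigma$ to $Y$ is everywhere nondegenerate, $G$ is generated by
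reflections.
\end{lem}
{\sc Proof of lemma. \quad}
Let $\tilde X\to X$ be the finite normal $G$-cover which is
bimeromorphic to $Y$. The quotient of $\tilde X$ by the subgroup
generated by the inertia groups of prime divisors is \'etale over $X$,
by purity of the branch locus. As $X$ is simply connected, these inertia
groups generate $G$.

Let $D\subset\tilde X$ be a prime divisor whose inertia group has order
$e>1$. Near a general point $x\in D$, choose a local equation $t$ of $D$
and a generator $g$ of the inertia group with $g^*t=\zeta t$, where
$\zeta=\exp(2\pi i/e)$. The equivariant map
$\psi:\tilde X\dashrightarrow Y$ is holomorphic at $x$, and $g$ fixes
$y=\psi(x)$. Choose coordinates $y_j$ centred at $y$ with
$g^*y_j=\zeta^{a_j}y_j$, $0\le a_j<e$.

Then $t^{a_j}$ divides $\psi^*y_j$. So the pullback by $\psi$ of a
holomorphic form of top degree vanishes along $D$ to order at least
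$\sum a_j-1$. On the other hand, $\sigma^n$ has no zeros on $X$, so its
pullback to $\tilde X$ vanishes along $D$ to order exactly $e-1$. Hence
$\sum a_j\le e$.

For a symplectic $g$ the nontrivial eigenvalues come in inverse pairs,
so the age is half the codimension of the fixed locus. This gives the
last assertion.
\qqed

\vspace{3mm}
In Case I, the pullback of $\sigma$ to the torus $Y$ is translation
invariant, hence everywhere nondegenerate. The group $G$ is nontrivial
because $h^{1,0}(X)=0$, so it contains a reflection. If $g_0$ is its
linear part, then $(g_0-1)Y$ is a subtorus of dimension two. Every
subtorus of $Y$ has dimension divisible by $m$, since $Z$ is a simple
torus. Thus $m=2$ and $k=n$. This argument did not assume $k>1$, so it
also proves (3) of Theorem \ref{main}.

In Case II, assume that $X$ is not simple, so that $k\ge2$. One of the
generators $g$ given by Lemma \ref{age} permutes some $c\ge2$ factors
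cyclically. At the fixed point, its eigenvalues on these factors are all
the $c$-th roots of the $m$ eigenvalues of $g^c$ on one factor. They
contribute at least $m(c-1)/2$ to the age. Hence $m=2$ and $k=n$. A
K\"ahler surface with $a=h^{1,0}=0$ is bimeromorphic to a $K3$ surface,
and bimeromorphic maps between $K3$ surfaces are isomorphisms. So we may
take the $Y_i$ to be $K3$ surfaces.

Conversely, the manifolds $Y$ in Theorem \ref{main} (1) are covered by
surfaces, so their finite quotients are not simple. This proves (1), and
the ``if'' part of (2).

\step{3}{The singularities of the quotient have symplectic resolutions.}

\begin{lem}\label{resolution}
Let $Y$ be a torus or a product of $K3$ surfaces, and let $G$ be a
finite group of automorphisms preserving a symplectic form, with $Y/G$
bimeromorphic to $X$. For $y\in Y$, write
$T_yY=U\oplus(T_yY)^{G_y}$ as a representation of the stabilizer $G_y$.
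Then $U/G_y$ has a projective symplectic resolution. In particular, if
$G_y\ne1$, then $G_y$ contains a reflection.
\end{lem}
{\sc Proof of lemma. \quad}
We first resolve $Y/G$. It is a K\"ahler space \cite{varouchas}; let
$\kappa$ be a K\"ahler class on it. Take a common resolution
$p:\hat X\to X$, $r:\hat X\to Y/G$ with $p$ projective. The class
$\alpha=p_*r^*\kappa$ is big and modified nef. Bimeromorphic irreducible
symplectic manifolds are isomorphic in codimension one, so by Theorem
\ref{cone} we may change $X$ and assume that $\alpha$ is nef.

We have $p^*\alpha-r^*\kappa=[E]$ for a $p$-exceptional real divisor
$E$. The form $p^*\sigma^n$ vanishes along every $p$-exceptional
divisor, while the corresponding form on the smooth locus of $Y/G$ has
no zeros. So $E$ is also $r$-exceptional. Since $-E$ is $p$-nef and $E$
is $r$-nef, the negativity lemma gives $E=0$. Therefore $r$ contracts
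every curve contracted by $p$, and it factors through a morphism
$\rho:X\to Y/G$. This is a symplectic resolution.

The map $\rho$ is an isomorphism over the smooth locus of $Y/G$, and
that locus has the same $H^2(\,\cdot\,,\R)$ as $Y/G$. So $H^2(X,\R)$ is
spanned by $\rho^*H^2(Y/G,\R)$ and the exceptional divisors $E_i$. Write
a K\"ahler class on $X$ as $\rho^*\beta-\sum c_i[E_i]$; after a small
perturbation the $c_i$ are rational. The fibres of $\rho$ are Moishezon,
so $-\sum c_iE_i$ is $\rho$-ample by the Nakai--Moishezon criterion.
Thus $\rho$ is the blow-up of the ideal
$\rho_*{\cal O}_X(-l\sum c_iE_i)$ for a suitable integer $l>0$.

Near the image of $y$, identify $Y/G$ with $T_yY/G_y$. The ideal is
defined there by lower bounds on the orders of vanishing along crepant
divisors. These orders are the monomial valuations attached to the
elements of age one in $G_y$ \cite{ir}. So the ideal is generated by a
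homogeneous ideal of $\C[U]^{G_y}$. The blow-up of $U/G_y$ in the latter
is smooth and symplectic over a neighbourhood of the origin, hence
everywhere by homogeneity. The last assertion follows from Theorem
\ref{local} (1).
\qqed

\step{4}{For $n\ge3$, a product of $K3$ surfaces gives $S^{[n]}$.}

Suppose that $X$ is bimeromorphic to $(S_1\times\dots\times S_n)/G$,
where the $S_i$ are $K3$ surfaces and $G$ permutes the projections. As
in Step 1, it permutes them transitively.

Let $\Delta_i\subset G$ be the subgroup of elements acting on the $i$-th
factor alone. The product of the $\Delta_i$ is normal in $G$, and the
minimal resolution of $S_i/\Delta_i$ is a $K3$ surface. Replacing $S_i$
by this surface and $G$ by $G/\prod\Delta_i$, we may assume that all
$\Delta_i$ are trivial.

A reflection in $G$ then exchanges two factors by means of an
isomorphism and its inverse, and is the identity on the others. By Lemma
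\ref{age} the reflections generate $G$, so the pairs of factors they
exchange form a connected graph. We use the reflections in a spanning
tree to identify all $S_i$ with one surface $S$. Then $G$ contains the
standard $\Sy_n$. Put
$$
 \Gamma=\{h\in{\rm Aut}(S):(h,h^{-1},1,\dots,1)\in G\}.
$$
For $h,h'\in\Gamma$, the commutator of $(h,h^{-1},1,\dots,1)$ and
$(h',1,h'^{-1},1,\dots,1)$ lies in $\Delta_1$. Hence $h$ and $h'$
commute, and $\Gamma$ is a finite abelian group of symplectic
automorphisms. As $G$ is generated by reflections,
$$
 G=\{(h_1,\dots,h_n)\in\Gamma^n:h_1\cdots h_n=1\}\rtimes\Sy_n .
$$
Lemma \ref{resolution} now has the following consequence.
\begin{quote}
$(*)$ If a point of $S^n$ has nontrivial stabilizer in $G$, then two of
its coordinates lie in the same $\Gamma$-orbit.
\end{quote}

Suppose that $1\ne g\in\Gamma$. Every nontrivial symplectic automorphism
of finite order of $S$ has at least two fixed points \cite{nikulin}. If
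$s$ and $s'$ are fixed by $g$, apply $(*)$ to $(s,s',x_3,\dots,x_n)$
with general $x_i$. We see that the fixed points of $g$ form a single
$\Gamma$-orbit. Since $\Gamma$ is abelian, they have a common stabilizer
$C$, and $C\ne\Gamma$ because the orbit has at least two points.

Take $h\in\Gamma\setminus C$, and let $s_1,s_2,s_3$ be fixed points of
$g$, $h$, $(gh)^{-1}$ respectively. Apply $(*)$ to
$(s_1,s_2,s_3,x_4,\dots,x_n)$ with general $x_i$. Two of the $s_i$ lie
in one orbit, and so have the same stabilizer. This stabilizer contains
two of the three elements, hence both $g$ and $h$. As it contains $g$,
it equals $C$, which contradicts $h\notin C$.

Thus $\Gamma=1$, and $X$ is bimeromorphic to $S^n/\Sy_n$, hence to
$S^{[n]}$.

\step{5}{For $n\ge3$, a torus gives $S^{[n]}$ or $K_n(A)$.}

Let $X$ be bimeromorphic to $Y/G$ with $Y=V/\Lambda$ a torus. After
dividing by the translations in $G$, we may assume that $G$ acts
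faithfully on $V$ through its linear parts. A finite subgroup of $Sp(V)$
lies in a compact symplectic group. So we regard $V$ as a right
$\HH$-vector space of dimension $n$ with a $G$-invariant Hermitian form
$\langle\ ,\ \rangle$. Lines, spans and independence are now taken over
the quaternions $\HH$.

The {\it root line} of a reflection $g\in G$ with linear part $g_0$ is
$(g_0-1)V$. Recall that a reflection has fixed points by definition. Let
$\RR$ be the set of root lines. A set of lines is {\it connected} if it
cannot be split into two nonempty mutually orthogonal subsets.

Every independent connected subset of $\RR$ spanning a subspace $U\ne V$
can be enlarged. Otherwise each root line would lie in $U$ or in
$U^\perp$. By Lemma \ref{age}, $G$ would then preserve $U$, and there
would be two independent invariant two-forms.

The two families in Theorem \ref{local} (2) have the following root
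lines, in terms of orthonormal vectors $e_i$:
$$
\begin{array}{lll}
 \mbox{type }A_k: & (e_i-e_j)\HH, & 1\le i<j\le k+1;\\
 \mbox{type }B_k: & e_i\HH,\ \ (e_i-e_j\gamma)\HH, &
                    1\le i\ne j\le k,\ \gamma\in\Gamma .
\end{array}
$$
In type $A$, all reflections have order two, and distinct root lines
make an angle of $\pi/3$ or $\pi/2$. In type $B$ the angle $\pi/4$
occurs.

\begin{lem}\label{roots}
Let $g_1,\dots,g_k\in G$, $k\ge3$, be reflections whose root lines
$\ell_1,\dots,\ell_k$ are independent and connected. Then the $g_i$ lie
in a stabilizer $G_y$ which is of type $A_k$ or $B_k$ on
$U=\ell_1\oplus\dots\oplus\ell_k$ and trivial on $U^\perp$.
\end{lem}
{\sc Proof of lemma. \quad}
Choose a component $M_i$ of the fixed locus of $g_i$. It is a translate
of a subtorus $T_i$ with tangent space $\ell_i^\perp$. As the $\ell_i$
are independent, the homomorphism $Y\to\prod Y/T_i$ is surjective, and
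so $\bigcap M_i\ne\emptyset$. Let $y$ be a general point of a component
of this intersection. Then $G_y$ fixes the component pointwise, so it is
trivial on $U^\perp$.

In a $G_y$-stable orthogonal decomposition of $U$ into symplectic
subspaces, each $\ell_i$ lies in one summand. By connectedness the
decomposition is trivial. Now apply Lemma \ref{resolution} and Theorem
\ref{local} (2).
\qqed

\vspace{3mm}
\noindent
{\it Case B. Two lines of $\RR$ make an angle of $\pi/4$.}
Extend them to an independent connected set of $n$ lines. By Lemma
\ref{roots}, $V$ has an orthonormal basis $e_1,\dots,e_n$ such that all
$e_i$ and $e_i-e_j$ span root lines.

Let $v=\sum e_iv_i$ be a unit vector spanning any root line. We claim
that
\begin{equation}\label{half}
 \sum_{i\in I}|v_i|^2\in\{0,\tfrac12,1\}
 \qquad\mbox{whenever } |I|=2 \mbox{ or } 3 .
\end{equation}
Let $U_I$ be the span of the $e_i$, $i\in I$. We may assume that $v$ is
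neither in $U_I$ nor orthogonal to it. The space $U_I$ has a connected
basis of root lines, given by $e_i$, $e_i-e_j$ and, if $|I|=3$,
$e_j-e_l$. Apply Lemma \ref{roots} to this basis together with $v\HH$.
The angle $\pi/4$ occurs, so we obtain a system of type $B$, with some
orthonormal basis $f_0,\dots,f_{|I|}$.

In type $B$, a connected set of root lines either spans a coordinate
subspace, or consists of lines $(f_a-f_b)\HH$ after the $f_a$ are
rescaled by elements of $\Gamma$. In the second case there is no angle
$\pi/4$. So $U_I$ is a coordinate hyperplane, say $f_0^\perp$. Then
$v\HH=(f_0-f_a\gamma)\HH$ for some $a$ and $\gamma$, and the sum in
(\ref{half}) is $1/2$. This proves the claim.

Subtracting a sum with $|I|=2$ from one with $|I|=3$, we find that each
$|v_i|^2$ is a multiple of $1/2$. So every root line is $e_i\HH$ or
$(e_i-e_j\gamma)\HH$ with $|\gamma|=1$.

Let $g$ be a reflection with root line $(e_i-e_j\gamma)\HH$. This line
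makes an angle of $\pi/3$ with $(e_j-e_l)\HH$, $l\ne i,j$. In a group of
type $A$ or $B$, the root line of a reflection of order greater than two
is a coordinate line, and makes only the angles $\pi/4$ and $\pi/2$ with
the other root lines. By Lemma \ref{roots}, $g$ has order two, and so it
exchanges $e_i\HH$ and $e_j\HH$. It follows that all reflections, and
hence all elements of $G$, permute the lines $e_i\HH$.

Each $e_i\HH$ is a root line, so it is tangent to a two-dimensional
subtorus $T'_i$ of $Y$. The lattice $\bigoplus(\Lambda\cap e_i\HH)$ is
stable under the linear parts of $G$. Hence $Y/G=(\prod T'_i)/G'$ for a
finite group $G'$ which permutes the projections. A reflection with root
line $e_i\HH$ lifts to a reflection in $G'$ acting on $T'_i$ alone. So
the subgroup $\Delta_i\subset G'$ of elements acting on $T'_i$ alone
fixes no nonzero holomorphic one-form on $T'_i$, and the minimal
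resolution $S_i$ of $T'_i/\Delta_i$ is a $K3$ surface. Now $X$ is
bimeromorphic to the quotient of $\prod S_i$ by $G'/\prod\Delta_i$. By
Step 4, it is bimeromorphic to some $S^{[n]}$.

\vspace{3mm}
\noindent
{\it Case A. No two lines of $\RR$ make an angle of $\pi/4$.}
Then Lemma \ref{roots} always gives type $A$. In particular, every
reflection has order two, and distinct root lines make an angle of
$\pi/3$ or $\pi/2$. Taking $k=n$, we obtain a point $y$ with
$G_y=\Sy_{n+1}$ acting on $V=\{v\in\HH^{n+1}:\sum v_i=0\}$.

Suppose that a vector $v$ with $|v|^2=2$ spans a root line other than
the $(e_i-e_j)\HH$. Then $|v_i-v_j|\in\{0,1\}$ for all $i,j$.

Assume first that three coordinates, say $v_1,v_2,v_3$, are distinct.
They form an equilateral triangle in $\HH$. Put $a=e_1-e_2$ and
$b=e_1-e_3$. The projection of $v$ to the span of $a,b$ has squared
length $1$, so the lines of $a,b,v$ are independent and connected. By
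Lemma \ref{roots} they lie in a system of type $A_3$. The root lines of
such a system are spanned by vectors with real inner products, so
$$
 \langle a,b\rangle\langle b,v\rangle\langle v,a\rangle
 =(v_1-v_3)\overline{(v_1-v_2)}
$$
must be real. This is false, as $v_1,v_2,v_3$ are not collinear.

So the coordinates of $v$ take two values, with multiplicities $\mu$ and
$\nu$. From $2=|v|^2=\mu\nu/(\mu+\nu)$ we get $\mu,\nu\ge3$. Hence there
are three mutually orthogonal vectors $e_i-e_j$, none of them orthogonal
to $v$. The projection of $v$ to their span has squared length $3/2$, so
the four lines are independent and connected. They must lie in a system
of type $A_4$. But in type $A$, a root line is non-orthogonal to at most
two mutually orthogonal root lines. This is a contradiction.

Therefore $\RR$ consists of the lines $(e_i-e_j)\HH$, and
$G=G_y=\Sy_{n+1}$. Take $y$ as the origin of $Y$, and write
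$V=\{v\in(\C^2)^{n+1}:\sum v_i=0\}$. Put
$$
 L=\{w\in\C^2:(w,-w,0,\dots,0)\in\Lambda\},\qquad A=\C^2/L,
$$
and let $A_0^{n+1}$ be the kernel of the sum map $A^{n+1}\to A$. The
lattice $\Lambda$ contains $L^{n+1}\cap V$. Subtracting from
$\lambda\in\Lambda$ its image under a transposition shows that
$\lambda_i-\lambda_j\in L$ for all $i,j$. So $Y=A_0^{n+1}/K$, where $K$
consists of points $(\tau,\dots,\tau)$ with $(n+1)\tau=0$.

Suppose that $K$ contains such a point of prime order. That order
divides $n+1$. So there is a point $x\in A_0^{n+1}$ whose coordinates
are distinct and form a union of cosets of $\langle\tau\rangle$. The
image of $x$ in $Y$ is fixed by a nontrivial permutation. It is not
fixed by a transposition $s$, because $sx-x$ is nonzero and has a zero
coordinate, and so is not in $K$. This contradicts Lemma
\ref{resolution}.

Hence $K=0$, and $X$ is bimeromorphic to $A_0^{n+1}/\Sy_{n+1}$, that is,
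to $K_n(A)$. This finishes the proof of Theorem \ref{main}.
\qed

\vspace{5mm}
\noindent
{\sc Proof of Corollary \ref{all}. \quad}
None of the listed manifolds is simple. By Theorem \ref{main}, it
remains to show that a non-projective $X$ with $a(X)>0$ has a Lagrangian
fibration.

Let $D\ne0$ be a member of a pencil without fixed components. Then
$q(D)\ge0$. Since $X$ is not projective, $q$ is negative semidefinite on
the N\'eron--Severi group \cite{huybrechts-b}. So $D$ is $q$-orthogonal
to that group. Thus $D$ is isotropic and has degree zero on every curve,
and it is nef by \cite{huybrechts-k}. By the strong SYZ theorem, $D$ is
semiample.

We conclude with Matsushita's argument \cite{matsushita}. For a K\"ahler
class $\omega$, polarizing the Fujiki relation
$\int\alpha^{2n}=c\,q(\alpha)^n$ gives
$$
 \int D^n\omega^n>0,\qquad \int D^{n+1}\omega^{n-1}=0,\qquad
 \int\sigma\bar\sigma D^n\omega^{n-2}=0 .
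$$
The first two relations show that the fibration defined by $D$ has an
$n$-dimensional base. The third shows that $\sigma$ vanishes on its
general fibre.
\qed

\end{document}
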